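\documentclass{amsart}
\usepackage{amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ker}{Ker}
\renewcommand{\Re}{\operatorname{Re}}

\title[Convergent normal forms for degenerate vector fields]
{Convergent normal forms and analytic classification for generic degenerate singularities of vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Poincar\'e domain from linear to quasihomogeneous vector fields on $\C^n$. If the leading part of
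an analytic vector field lies in this domain, then the vector field and all its analytic unfoldings have a
convergent normalization. In contrast with the linear case, the domain is open and of full measure among
homogeneous vector fields of any order $q\geq2$, in every dimension. The same is true for the leading parts of
three or more coupled Takens--Bogdanov systems. For these generic singularities we obtain a unique convergent
normal form, and hence an analytic classification, without any small denominator condition.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}
This article deals with the analytic classification, in any dimension, of singularities of vector fields whose
eigenvalues all vanish. The main examples are singularities with zero linear part and coupled Takens--Bogdanov
systems.

Much is known in the plane. The formal normal form of Takens \cite{Ta} can be reached by an analytic
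transformation \cite{SZ1,Lo}. For generic degenerate planar singularities, formal equivalence implies analytic
equivalence, and their classification (Thom's problem) has been studied in detail; see \cite{CM,ORV1,ORV2}.

In higher dimension the general results are of Gevrey type. Building on \cite{IL}, Lombardi and Stolovitch
\cite{LS} attach generalized small denominators $a_\delta$ to a quasihomogeneous vector field $S$. These are the
smallest nonzero singular values of $U\mapsto[S,U]$ in degree $\delta$, for a fixed inner product in which
monomials are orthogonal. Under the Siegel condition $a_\delta\geq\gamma\delta^{-\tau}$ they obtain a Gevrey
normalization of the perturbations of $S$, with an exponentially small remainder. Bonckaert and Verstringe
\cite{BV} used representations of $\mathrm{sl}(2,\C)$ to verify this condition for every nilpotent linear $S$, and
raised the question of convergence. Convergence holds when the formal normal form satisfies a nilpotent version of
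Bruno's condition (A) \cite{SV}, which imposes infinitely many constraints. The reduction to the multidimensional
Takens form can diverge \cite{SZ2}.

We show here that a generic \emph{nonlinear} leading part has no small denominators at all, provided that the
inner product is built from its flow. The normal form then converges, and it is a complete invariant.

Fix positive integer weights $p_1,\ldots,p_n$ and write $\zeta\cdot x=(\zeta^{p_1}x_1,\ldots,\zeta^{p_n}x_n)$.
Let $\cP_\delta$ be the space of polynomials with $f(\zeta\cdot x)=\zeta^\delta f(x)$, and let $\cV_\delta$ be the
space of vector fields $\sum U_i\,\partial/\partial x_i$ with $U_i\in\cP_{\delta+p_i}$. Their elements are called
quasihomogeneous of degree $\delta$. Let $S\in\cV_d$ with $d\geq0$. A \emph{perturbation} of $S$ is a vector field
$S+R$, where $R$ has only terms of degree $>d$. A transformation $\id+U$ is \emph{strict} if $U$ has only terms of
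degree $>0$. A formal series is Gevrey-$\alpha$ if its coefficients in degree $\delta\geq0$ are bounded by
$C^{\delta+1}(\delta!)^\alpha$. Orbits are always taken in complex time. The \emph{hull} of a compact set
$K\subset\C^n$ is
\[
\widehat K=\{x\in\C^n:\ |f(x)|\leq\sup\nolimits_K|f|\ \text{ for all $\delta$ and all $f\in\cP_\delta$}\}.
\]

\begin{definition}\label{def:P}
The vector field $S$ lies in the \emph{Poincar\'e domain} if there is a nonempty compact set $K$ such that every
orbit of $S$ that meets $K$ also meets the interior of $\widehat K$.
\end{definition}

For a diagonal linear $S$ this is the classical condition; see remark \ref{rem:lim}.

\begin{theorem}\label{thm:conv}
Let $S$ lie in the Poincar\'e domain. There are decompositions
$\cV_{\delta+d}=[S,\cV_\delta]\oplus\cW_{\delta+d}$, $\delta\in\Z$, with the following properties. Call
$S+R'$ a \emph{normal form} if each quasihomogeneous component of $R'$ lies in the corresponding $\cW_\delta$.
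\begin{enumerate}
\item Every analytic perturbation of $S$ is brought to an analytic normal form by a strict analytic
transformation. The same holds with `analytic' replaced throughout by `formal Gevrey-$\alpha$'.
\item Every analytic family $X(x,\varepsilon)$, $\varepsilon\in(\C^l,0)$, for which $X(\cdot,0)$ is a
perturbation of $S$, is brought to normal form by an analytic family of changes of variables.
\item Every formal conjugacy between an analytic perturbation of $S$ and another analytic vector field converges.
\end{enumerate}
\end{theorem}

One suitable solution is enough to verify the hypothesis.

\begin{theorem}\label{thm:crit}
Let $d\geq1$. Suppose that $S$ has a solution $x(t)$ along a ray or spiral $t=e^{\kappa u}$, $u\geq u_0$, with
$\Re\kappa>0$, such that $x_i(t)=O(|t|^{-p_i/d})$ for all $i$. If no nonzero quasihomogeneous polynomial vanishes
identically on this solution, then $S$ lies in the Poincar\'e domain.
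\end{theorem}

Now let $Q:\C^k\to\C^k$ be a homogeneous polynomial map of degree $q\geq2$. Let $S_Q$ be the vector field on
$\C^{km}$ that corresponds to the system
\begin{equation}\label{eq:sys}
x^{(m)}=Q(x),\qquad x\in\C^k .
\end{equation}
If $x^{(i)}$ is given the weight $m+i(q-1)$, then $S_Q$ has degree $d=q-1$. For $m=1$, the perturbations of the
fields $S_Q$ are all the singularities with vanishing $(q-1)$-jet, and strict means tangent to the identity. For
$q=2$ they include, up to a linear change of variables, every vector field whose linear part consists of $k$
nilpotent Jordan blocks of size $m$. Indeed, a nonlinear monomial has weight at least $2m$, with equality only if it
is quadratic in $x^{(0)}$. The case $m=q=2$ is that of $k$ coupled Takens--Bogdanov systems.

\begin{theorem}\label{thm:gen}
Let $q\geq2$, and let either $m=1$ and $k\geq2$, or $m\geq2$ and $k\geq3$. For all $Q$ in an open set of full
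measure, $S_Q$ lies in the Poincar\'e domain, and every analytic perturbation of $S_Q$ is strictly analytically
conjugate to exactly one normal form.

The strict analytic conjugacy classes of perturbations of $S_Q$ are therefore in bijection with the convergent
series $\sum_{\delta>d}R'_\delta$, $R'_\delta\in\cW_\delta$.
\end{theorem}

We know of no published result of this kind in dimension three or more. The next theorem shows that the change of
inner product is essential.

\begin{theorem}\label{thm:sieg}
Let $n,q\geq2$ and let all weights be $1$. Take the inner product of \cite{LS,BV}, for which the monomials are
orthogonal and $\|x^\beta\|^2=\beta!/|\beta|!$. For all $S$ in a nonempty open subset of the Poincar\'e domain of
$\cV_{q-1}$, we have $a_\delta\leq(4/5)^\delta$ for large $\delta$. In particular no Siegel condition holds there.
\end{theorem}

\begin{remark}\label{rem:lim}\upshape
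A nonconstant quasihomogeneous first integral $f$ excludes $S$ from the Poincar\'e domain, because
$|f|<\sup_K|f|$ in the interior of $\widehat K$. For $S=\sum\lambda_ix_i\,\partial/\partial x_i$ and unit weights,
the same argument applies to $\prod|x_i|^{b_i}$ if $\sum b_i\lambda_i=0$, $b_i\geq0$, $\sum b_i=1$. If $0$ is not in
the convex hull of the $\lambda_i$, any ball around $0$ serves as $K$.

Theorem \ref{thm:conv} thus does not apply to a nilpotent linear $S$. The normal form of theorem \ref{thm:gen}
uses $Q$ as well as the linear part, and we make no claim about the convergence of the normal form in \cite{BV}.
Jordan blocks of unequal sizes are not treated. The bound $k\geq3$ is sharp for $m=q=2$. If $k\leq2$, counting
equations gives a symmetric matrix $T\neq0$ for which $TQ$ is a gradient, and hence an energy integral.
\end{remark}

In section \ref{sec:back} we set up the normal form procedure and prove a variant of Stolovitch's big
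denominators theorem \cite{St}. Section \ref{sec:hull} contains two facts on the growth of polynomials. The inner
product is constructed in section \ref{sec:inner}, and the solutions needed for theorem \ref{thm:gen} in section
\ref{sec:sol}. The theorems are proved in section \ref{sec:main}.

\section{Background and notation}\label{sec:back}
The formal procedure is that of \cite{LS,BV}, with parameters added. The letter $C$ denotes constants that do not
depend on the degree, and $\partial_i=\partial/\partial x_i$.

\subsection{Setting}
Let $X(x,\varepsilon)$ be a formal family such that $X(\cdot,0)$ is a perturbation of $S$. The case without
parameters is included. Give the parameters the weight $p_0=d+1+\max p_i$. Then all terms of $X-S$ have total
degree $>d$. Put
\[
d_0U=[S,U]=DU.S-DS.U,\qquad d_0:\cV_\delta\to\cV_{\delta+d}.
\]
For $\Phi=\id+U$, the relation $\Phi^*X=S+R'$ means $X\circ\Phi=D\Phi.(S+R')$, that is,
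\begin{equation}\label{eq:conj}
R'+d_0U=X(x+U,\varepsilon)-S-DS.U-DU.R'.
\end{equation}
We look for $U=\sum_{\delta\geq1}U_\delta$ and $R'=\sum_{\delta\geq1}R'_{d+\delta}$, where the index is the total
degree. The terms of total degree $d+\delta$ on the right of \eqref{eq:conj} involve only the $U_\nu$ and
$R'_{d+\nu}$ with $\nu<\delta$.

\subsection{The complementary subspaces}
An inner product on polynomials gives one on vector fields, by summing over the components. Let $\cU_\delta$ be the
orthogonal complement of $\Ker d_0$ in $\cV_\delta$, and let $\cW_{\delta+d}$ be that of $d_0\cV_\delta$ in
$\cV_{\delta+d}$. The map $(V,W)\mapsto d_0V+W$ is an isomorphism from $\cU_\delta\times\cW_{\delta+d}$ to
$\cV_{\delta+d}$. Hence \eqref{eq:conj} has a unique formal solution for which the coefficient of each power of
$\varepsilon$ in $U$ has its components in the spaces $\cU_\nu$, and likewise for $R'$ and the spaces $\cW_\nu$.
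We call $\Phi_X=\id+U$ the \emph{distinguished normalization} of $X$.

\subsection{Big denominators}
Let $\|f\|_1$ be the sum of the moduli of the coefficients of $f$.

\begin{definition}
An inner product is \emph{adapted} to $S$ if there are positive constants $A,C,\gamma,\delta_0$ such that, for all
$f\in\cP_\delta$ and $g\in\cP_{\delta'}$,
\begin{itemize}
\item[(A1)] $A^{-\delta-1}\|f\|_1\leq\|f\|\leq A^{\delta+1}\|f\|_1$,
\item[(A2)] $\|\partial_if\|\leq C\delta\|f\|$,
\item[(A3)] $\|fg\|\leq C(\delta+1)^{n+1}\|f\|\,\|g\|$,
\item[(A4)] $\|d_0V\|\geq\gamma\delta\|V\|$ for all $V\in\cV_\delta$ with $\delta\geq\delta_0$.
\end{itemize}
\end{definition}

The gain of a factor $\delta$ in (A4) compensates for the derivative in the term $DU.R'$. This is the principle of
Poincar\'e's theorem and of \cite{St}. We include a proof because our norms are different.

\begin{proposition}\label{prop:maj}
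Suppose that the inner product is adapted. If $X$ is analytic, or Gevrey-$\alpha$, then so are $\Phi_X$ and
$\Phi_X^*X$.
\end{proposition}
\begin{proof}
For a polynomial $f=\sum f_{\delta,\beta}\,\varepsilon^\beta$ with $f_{\delta,\beta}\in\cP_\delta$, put
\[
N(f)=2^{n+1}C\sum(\delta+1)^{n+1}\|f_{\delta,\beta}\|,
\]
with $C$ from (A3). Applying (A3) with $\delta\leq\delta'$ gives $N(fg)\leq N(f)N(g)$. Extend $N$ to vector fields
by summing over the components. For $V\in\cU_\nu$ and $W\in\cW_{\nu+d}$ we have
\begin{equation}\label{eq:lin}
N(V)+\sum\nolimits_iN(\partial_iV)+N(W)\leq C\,N(d_0V+W).
\end{equation}
For $\nu\geq\delta_0$ this follows from (A2), (A4) and the orthogonality of $d_0V$ and $W$. Only finitely many other
degrees occur, and for those it follows from the injectivity of $(V,W)\mapsto d_0V+W$.

Put $z_\delta=N(U_\delta)+\sum_iN(\partial_iU_\delta)+N(R'_{d+\delta})$ and $z(t)=\sum_{\delta\geq1}z_\delta t^\delta$.
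Write $X$ as a sum of monomials $c\,x^\beta\varepsilon^{\beta'}\partial_i$, of total degree $d+e$ with $e\geq0$. With
$M=\max N(x_i)$, and summing over these monomials, define
\[
H(t,Z)=\sum|c|\,t^e(M+Z)^{|\beta|},\qquad G(t,Z)=H(t,Z)-H(0,0)-H_Z(0,0)Z .
\]
The monomials with $e=0$ are those of $S$, so the two terms removed correspond to $S$ and $DS.U$. By
\eqref{eq:conj} and \eqref{eq:lin}, the series $z$ is majorized coefficientwise by $C(z^2+G(t,z))$.

Suppose that $X$ is analytic. Since $|\beta|+|\beta'|\leq e+p_0$, the series $G$ converges near $(0,0)$. It has
nonnegative coefficients, and $G(0,0)=G_Z(0,0)=0$. So $Z=C(Z^2+G(t,Z))$ has an analytic solution with $Z(0)=0$, and
by induction this solution majorizes $z$. By (A1), $U$ and $R'$ converge.

In the Gevrey case, divide $z_\delta$ by $(\delta!)^\alpha$ and each $|c|$ by $(e!)^\alpha$. The majorization
remains true because $\delta_1!\cdots\delta_r!\leq(\delta_1+\cdots+\delta_r)!$, and we conclude in the same way.
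\end{proof}

\section{Polynomials on balls and on thin tubes}\label{sec:hull}
Balls are closed Euclidean balls. For a ball $B$, we write $rB$ for the concentric ball with $r$ times the radius.
In $L^2$ of the unit ball the monomials are orthogonal, and $\|x^\beta\|^2=\pi^n\beta!/(n+|\beta|)!$. Hence a
polynomial $F_l$ that is homogeneous of degree $l$ in the ordinary sense satisfies
\begin{equation}\label{eq:ball}
|F_l(x)|^2\leq\frac{(n+l)!}{\pi^n\,l!}|x|^{2l}\|F_l\|^2,\qquad
\sum\nolimits_i\|\partial_iF_l\|^2=l(l+n)\|F_l\|^2 .
\end{equation}
Summing the first estimate over $l$ with the Cauchy--Schwarz inequality gives the following standard fact.

\begin{lemma}\label{lem:ball}
Let $B$ be a ball and $r\geq1$. Every polynomial $f$ of ordinary degree at most $\delta$, in particular every
$f\in\cP_\delta$, satisfies
\[
\sup\nolimits_{rB}|f|\leq C(\delta+1)^{(n+1)/2}\,r^\delta\,\|f\|_{L^2(B)},
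\]
where $C$ depends only on $n$ and the radius of $B$.
\end{lemma}

We need two classical results on plurisubharmonic functions on $\C^n$.
\begin{enumerate}
\item A sequence that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a
subsequence that converges in $L^1_{\rm loc}$ to a plurisubharmonic function $\psi\not\equiv-\infty$
\cite[Sections 3.2 and 4.1]{Ho}.
\item (Siu \cite{Siu}.) Let $\psi\not\equiv-\infty$ and $\theta>0$. The points $a$ at which the Lelong number
$\liminf_{x\to a}\psi(x)/\log|x-a|$ is at least $\theta$ form a proper closed analytic subset.
\end{enumerate}
The next lemma says that a thin tube around a transcendental set has a large hull. The idea of producing an
algebraic relation from the poles of a limit of logarithms of polynomials is due to Bombieri \cite{Bo}.

\begin{lemma}\label{lem:tube}
Let $\Gamma$ be a compact set on which no nonzero quasihomogeneous polynomial vanishes identically, and let
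$\Gamma_\rho$ be its closed $\rho$-neighbourhood. Let $B\supset\Gamma_1$ be a ball centred at $0$, and let
$\theta>0$. For all small $\rho>0$, the hull of $\Gamma_\rho$ contains $\zeta\cdot B$ whenever
$|\zeta|\leq\rho^\theta$.
\end{lemma}
\begin{proof}
Otherwise there are $\rho_\nu\to0$ and $f_\nu\in\cP_{\delta_\nu}$, $\delta_\nu\geq1$, such that the functions
$\psi_\nu=\delta_\nu^{-1}\log|f_\nu|$ satisfy
\[
\sup\nolimits_B\psi_\nu=0,\qquad \psi_\nu\leq\theta\log\rho_\nu\ \text{ on }\Gamma_{\rho_\nu}.
\]
We have $\psi_\nu(\zeta\cdot x)=\psi_\nu(x)+\log|\zeta|$, so the $\psi_\nu$ are locally uniformly bounded above. By
(1), a subsequence converges to some $\psi\not\equiv-\infty$, which has the same homogeneity.

Let $a\in\Gamma$. The supremum of $\psi_\nu$ on $\{|x-a|\leq r\}$ is a convex function of $\log r$. It is at most
$\theta\log r$ for $r=\rho_\nu$ and for $r=1$, hence also in between. In the limit,
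$\psi(x)\leq\theta\log|x-a|$ for $|x-a|<1$. So $\Gamma$ lies in the proper analytic set $Z$ given by (2).

By homogeneity $Z$ is invariant under the maps $x\mapsto\zeta\cdot x$, and so it contains $0$. Take a nonzero
holomorphic germ $g=\sum g_\delta$ at $0$, with $g_\delta\in\cP_\delta$, that vanishes on $Z$. For $a\in Z$ and small
$\zeta$ we have $\sum\zeta^\delta g_\delta(a)=0$. Hence every $g_\delta$ vanishes on $\Gamma$, a contradiction.
\end{proof}

\section{Construction of an adapted inner product}\label{sec:inner}
Let $S$ and $K$ be as in definition \ref{def:P}. By compactness, $K$ is covered by finitely many balls $B_j$ with
the following property. There is a smooth path $t_j:[0,1]\to\C$ such that the solution of
\[
\frac{d}{d\tau}\varphi_{j,\tau}=t_j'(\tau)\,S\circ\varphi_{j,\tau},\qquad\varphi_{j,0}=\id,
\]
exists on a neighbourhood of $2B_j$ for $0\leq\tau\leq1$, and $\varphi_{j,1}(B_j)$ lies in the interior of
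$\widehat K$. Choose $\sigma>0$ so small that
\begin{equation}\label{eq:in}
e^{2\sigma}\cdot\varphi_{j,1}(B_j)\subset\operatorname{int}\widehat K\qquad\text{for all }j.
\end{equation}
The same data serve for all vector fields in $\cV_d$ close to $S$. In particular the Poincar\'e domain is open.

As in the construction of Lyapunov norms, we average along the flow with an exponential weight. Put
$\chi_{j,\tau}(x)=e^{\sigma\tau}\cdot\varphi_{j,\tau}(x)$ and
\begin{equation}\label{eq:inner}
\langle f,g\rangle=\sum_j\int_0^1\!\!\int_{B_j}(f\bar g)(\chi_{j,\tau}(x))\,dx\,d\tau ,
\end{equation}
where $dx$ is Lebesgue measure.

\begin{proposition}\label{prop:ad}
The inner product \eqref{eq:inner} is adapted to $S$. The number $\delta_0$ can be taken constant on a
neighbourhood of $S$ in $\cV_d$.
\end{proposition}
\begin{proof}
The maps $\chi_{j,\tau}$ are injective and holomorphic. By compactness, their derivatives and the inverses of their
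derivatives are uniformly bounded on $2B_j$. The sets $\chi_{j,\tau}(2B_j)$ lie in a fixed ball, and each
$\chi_{j,\tau}(B_j)$ contains a ball of a fixed radius. Lemma \ref{lem:ball} and Cauchy's estimates now give (A1).

To prove (A2), let $\delta\geq1$, fix $j$ and $\tau$, and put $F=f\circ\chi_{j,\tau}$. The same facts give
\[
\|F\|_{L^2(2B_j)}\leq A^\delta\|F\|_{L^2(B_j)},
\]
with $A>1$ independent of $f$, $j$ and $\tau$. Identify $B_j$ with the unit ball, and expand $F=\sum F_l$ into
ordinary homogeneous polynomials. With norms in $L^2(B_j)$, we get $\sum4^l\|F_l\|^2\leq A^{2\delta}\|F\|^2$. If
$2^l\leq A^{2\delta}$, then $l(l+n)\leq C\delta^2$. Otherwise $l(l+n)\leq C2^l\leq C4^lA^{-2\delta}$. So
\eqref{eq:ball} gives $\sum_i\|\partial_iF\|^2\leq C\delta^2\|F\|^2$. The chain rule, followed by integration over
$\tau$ and summation over $j$, gives (A2).

Next consider the function $(\tau,x)\mapsto f(\chi_{j,\tau}(x))$ on $[0,1]\times B_j$. By repeated use of (A2), its
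derivatives of order at most $n+1$ have $L^2$ norm at most $C(\delta+1)^{n+1}\|f\|$. The domain is convex, of real
dimension $2n+1$. Sobolev's embedding theorem therefore gives a bound of the same form for the supremum, and
(A3) follows.

For (A4), let $V\in\cV_\delta$ with $\delta\geq1$. Define a curve $w=(w_j)$ in the Hilbert space
$\bigoplus_jL^2(B_j,\C^n)$ by
\[
w_j(\tau)=e^{\sigma\delta\tau}(D\varphi_{j,\tau})^{-1}\,V\circ\varphi_{j,\tau}.
\]
Differentiation gives
\[
w_j'-\sigma\delta w_j=t_j'(\tau)\,e^{\sigma\delta\tau}(D\varphi_{j,\tau})^{-1}\,(d_0V)\circ\varphi_{j,\tau}.
\]
We have $V_i\circ\chi_{j,\tau}=e^{\sigma\tau(\delta+p_i)}V_i\circ\varphi_{j,\tau}$, and similarly for $d_0V$. Hence
\begin{equation}\label{eq:w}
\|V\|^2\leq C\int_0^1\|w\|^2d\tau,\qquad\int_0^1\|w'-\sigma\delta w\|^2d\tau\leq C\|d_0V\|^2 .
\end{equation}
By \eqref{eq:in} and the definition of the hull, $|V_i|\leq e^{-2\sigma\delta}\sup_K|V_i|$ on $\varphi_{j,1}(B_j)$.
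The balls $B_j$ cover $K$, and $w_j(0)=V|_{B_j}$. So lemma \ref{lem:ball} gives
\[
\|w(1)\|\leq Ce^{-\sigma\delta}\sup\nolimits_K|V|\leq Ce^{-\sigma\delta}\delta^{(n+1)/2}\|w(0)\| .
\]
Thus $\|w(1)\|\leq\|w(0)\|$ for $\delta\geq\delta_0$, where $\delta_0$ is locally uniform in $S$. For such $\delta$,
\begin{align*}
\sigma\delta\int_0^1\|w\|^2d\tau
&=\frac{\|w(1)\|^2-\|w(0)\|^2}{2}-\Re\int_0^1\langle w'-\sigma\delta w,w\rangle\,d\tau\\
&\leq\Big(\int_0^1\|w'-\sigma\delta w\|^2d\tau\Big)^{1/2}\Big(\int_0^1\|w\|^2d\tau\Big)^{1/2}.
\end{align*}
Together with \eqref{eq:w}, this proves (A4).
\end{proof}

\section{Construction of some transcendental solutions}\label{sec:sol}
Let $k,m,q$ be as in theorem \ref{thm:gen}. We look for solutions of \eqref{eq:sys} that are asymptotic to a
self-similar one, by the method of Lyapunov and Kovalevskaya (see \cite{KF}). Put $a=m/d$ and
\[
P_i(z)=(-1)^i(z+a)(z+a+1)\cdots(z+a+i-1),\qquad P=P_m .
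\]
Then $(d/dt)^it^{-a-z}=P_i(z)t^{-a-z-i}$. Since $a+m=qa$, we have $P(1)=qP(0)$.

Let $s=t^{-\lambda}$ and $\Theta=\lambda s\,d/ds$. The function $x=t^{-a}y(s)$ solves \eqref{eq:sys} if
\begin{equation}\label{eq:y}
P(\Theta)y=Q(y).
\end{equation}
The corresponding solution of $S_Q$ is $t^{-1/d}\cdot Y(s)$, where $Y=(P_i(\Theta)y)_{0\leq i<m}$.

Let $e_1,\ldots,e_k$ be the standard basis of $\C^k$. We consider the maps
\begin{equation}\label{eq:Q}
Q(x)=P(0)x_1^qe_1+x_1^{q-1}\sum_{i\geq2}\mu_ix_ie_i+H(x),\qquad\mu_2=P(\lambda),
\end{equation}
where $H$ is homogeneous of degree $q$, with components in the ideal $(x_2,\ldots,x_k)^2$. They are parametrized by
the affine space $\cA$ with coordinates $(\lambda,\mu_3,\ldots,\mu_k,H)$. With $\mu_1=P(1)$, we have
$DQ(e_1)=\operatorname{diag}(\mu_1,\ldots,\mu_k)$. We say that a property holds for \emph{very general} parameters
if it holds outside a countable union of proper algebraic subsets of $\cA$.

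Suppose that $\lambda\neq0$ and that $P(j\lambda)\neq\mu_i$ for all $i$ and all $j\geq2$. Then \eqref{eq:y} has a
unique formal solution $y=e_1+se_2+O(s^2)$. Its $j$th coefficient is obtained by applying
$(P(j\lambda)-DQ(e_1))^{-1}$ to a polynomial in the earlier ones. So the coefficients are rational functions on
$\cA$, with poles only on the excluded hypersurfaces. The inverses are bounded uniformly in $j$. Hence $y-e_1$ is
majorized by the solution of an equation $Z=s+C(Z^2+\cdots+Z^q)$ with $Z(0)=0$, and $y$ converges.

Let $\F_0$ be the splitting field of $(P(z)-\mu_1)(P(z)-\mu_2)$ over $\C(\lambda)$, and let
$\F=\F_0(\mu_3,\ldots,\mu_k)$.

\begin{lemma}\label{lem:roots}
The $2m$ roots $r\in\F_0$ of this polynomial are pairwise distinct modulo $\Z\lambda$. The only one for which
$r/\lambda$ is constant is $r=\lambda$.
\end{lemma}
\begin{proof}
The critical points of $P$ lie in the interval $[-a-m+1,-a]$, where $|P|\leq m!<|P(1)|$. So the roots of $P=\mu_1$
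are distinct constants. Put $b=a+(m-1)/2>0$. As $\lambda\to\infty$, the roots of $P(z)=P(\lambda)$ are
$\omega(\lambda+b)-b+o(1)$, one for each $m$th root of unity $\omega$. No two of them differ by a multiple of
$\lambda$. If $P(r)=\mu_1$, an identity $P(r+j\lambda)=P(\lambda)$ fails at $\lambda=0$. Finally, for a constant
$c$, the identity $P(c\lambda)=\mu_1$ fails at $\lambda=0$, and $P(c\lambda)=P(\lambda)$ forces $c=1$ because
$P'(0)\neq0$.
\end{proof}

Suppose that $k\geq3$. For $3\leq i\leq k$ and for each root $r$, define series in $\F[[s]]$ by
\[
\eta_i=\sum_{j\geq2}\eta_{i,j}s^j,\quad\eta_{i,j}=\prod_{l=2}^j\frac1{P(l\lambda)-\mu_i},\qquad
I_r=\sum_{j\geq3}\frac{\eta_{3,j-1}}{j\lambda-r}\,s^j .
\]
They satisfy
\begin{equation}\label{eq:eta}
(P(\Theta)-\mu_i)\eta_i=s\eta_i+s^2,\qquad(\Theta-r)I_r=s\eta_3 .
\end{equation}

\begin{lemma}\label{lem:ind}
The $km$ series $s$, $\Theta^l\eta_i$ $(3\leq i\leq k,\ 0\leq l<m)$ and $I_r$ $(r\neq\lambda)$ are algebraically
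independent over $\F$.
\end{lemma}
\begin{proof}
\emph{Step 1: the series $s$ and $\Theta^l\eta_i$ are independent.} The field $\F$ is algebraic over
$\C(\lambda,\mu)$, where $\mu=(\mu_3,\ldots,\mu_k)$. So we may suppose, for a contradiction, that a nonzero
polynomial $G(s,\xi)$ over $\C[\lambda,\mu]$ vanishes at $\xi_{il}=\Theta^l\eta_i$. Take $G$ of minimal degree in
$\xi$. At this point we then have, for some $e\geq0$,
\[
\partial G/\partial\xi_{il}=s^e(\omega_{il}+O(s)),
\]
where the $\omega_{il}$ are not all zero. Put $\omega_i(z)=\sum_{l<m}\omega_{il}z^l$, and fix $i$ with
$\omega_i\neq0$.

Let $j>e+1$. Expand $G$ around the truncation of $\xi(s)$ below order $j$. The quadratic remainder is $O(s^{2j})$,
so the coefficient of $s^{j+e}$ gives
\[
c_j+\sum\nolimits_{i'}\omega_{i'}(j\lambda)\,\eta_{i',j}=0 .
\]
Here $c_j$ and the $\omega_{i'l}$ are polynomials in $\lambda$, $\mu$ and the $\eta_{i',j'}$ with $j'<j$. Along the
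hypersurface $\mu_i=P(j\lambda)$, the only one of these quantities with a pole is $\eta_{i,j}$. So
$\omega_i(j\lambda)$ vanishes on this hypersurface.

Substitute $\mu_i=P(z)$ in $\omega_i(z)$. The resulting rational function vanishes on infinitely many hyperplanes
$z=j\lambda$, and hence identically. This is impossible, since $\deg\omega_i<m$, while $z$ has degree $m$ over the
field generated by $\lambda$, $P(z)$ and the remaining $\mu_{i'}$.

\emph{Step 2: for $r\neq\lambda$, the series $I_r$ is not in the field $\LL=\F(s,\Theta^l\eta_i)$.} Suppose that
$I_r=G_1/G_2$, where $G_1$ and $G_2$ are polynomials in $s$ and the $\Theta^l\eta_i$, with coefficients in $\F$. Let
$g$ be the lowest nonzero coefficient of the series $G_2$.

The field $\F_0$ is the function field of a compact Riemann surface. Each point of this surface defines a valuation
on $\F_0$. Extend it to $\F$ by giving a polynomial in $\mu$ the least valuation of its coefficients. At all but
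finitely many points, $\lambda$ and $g$ are units and the coefficients of the polynomials $G_1,G_2$ are integral. At
such a point every $P(l\lambda)-\mu_i$, $i\geq3$, is a unit, and so is every $\eta_{i,j}$. Hence all coefficients of
the series $G_1/G_2$ are integral there.

But $r/\lambda$ is nonconstant, so it takes an integer value $j\geq3$ at one of these points. There the $j$th
coefficient of $I_r$ is not integral, a contradiction.

\emph{Step 3: the $I_r$, $r\neq\lambda$, are independent over $\LL$.} This is the classical argument of Ostrowski
and Kolchin \cite{Ko}. By \eqref{eq:eta}, $\Theta$ is a derivation of $\LL$. Extend it to the polynomial ring
$\LL[T_r:r\neq\lambda]$ by $\Theta T_r=rT_r+s\eta_3$. The ideal of relations among the $I_r$ is stable under
$\Theta$.

Suppose that this ideal is nonzero. Take a monic element $G$ whose leading monomial $T^\beta$, in graded
lexicographic order, is minimal. Then $\beta\neq0$, and minimality gives $\Theta G=(\sum\beta_rr)G$. Choose $r_0$
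with $\beta_{r_0}>0$, and write $T^\beta=T_{r_0}T^{\beta'}$. The derivative $\ell=(\partial/\partial T)^{\beta'}G$
has the form $c+\sum c_rT_r$ with $c_{r_0}\neq0$. Since
$[\partial/\partial T_r,\Theta]=r\,\partial/\partial T_r$, it satisfies $\Theta\ell=r_0\ell$. Therefore
\[
\Theta c_r=(r_0-r)c_r,\qquad\Theta(\ell(I))=r_0\,\ell(I).
\]
The eigenvalues of $\Theta$ on $\F((s))$ lie in $\Z\lambda$. By lemma \ref{lem:roots}, $c_r=0$ for $r\neq r_0$, and
$\ell(I)=0$. So $I_{r_0}\in\LL$, which contradicts step 2.
\end{proof}

\begin{proposition}\label{prop:dense}
For very general parameters, no nonzero quasihomogeneous polynomial vanishes identically on the curve $Y(s)$.
\end{proposition}
\begin{proof}
For $m=1$ and $k=2$ this holds because $y_2/y_1$ is not constant. For $k\geq3$ we show that the components of $Y$
are algebraically independent.

The monomials in $Y$ up to a given degree are linearly independent exactly when some maximal minor of their
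matrix of coefficients is nonzero. These minors are rational functions on $\cA$. It is therefore enough to prove
algebraic independence over $\F(h)$ for the following subfamily, where $h$ is an indeterminate:
\[
H(x)=x_1^{q-2}\Big(h^2x_2x_3\,e_1+h\,x_2x_3\,e_2+\sum_{i\geq3}(x_2x_i+x_2^2)\,e_i\Big).
\]
The coefficients of $y=(y_1,\ldots,y_k)$ are now polynomials in $h$. From \eqref{eq:y} and the uniqueness of its
solution we find successively
\[
y_1=1+h^2v_1,\qquad y_2=s+hv_2,\qquad y_i\equiv\eta_i\pmod h\quad(i\geq3).
\]
Here $v_1,v_2=O(s^2)$, and $(P(\Theta)-\mu_i)v_i\equiv s\eta_3\pmod h$ for $i=1,2$.

For $i\in\{1,2\}$ and a root $r$ of $P=\mu_i$, put $E_r(z)=(P(z)-\mu_i)/(z-r)$. Then
$E_r(\Theta)v_i\equiv I_r\pmod h$. The roots are simple, so for each $i$ the $E_r$ form a basis of the polynomials
of degree $<m$, as do $P_0,\ldots,P_{m-1}$. For $i=2$ we have $E_\lambda(\lambda)=P'(\lambda)\neq0$, and
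$E_r(\lambda)=0$ if $r\neq\lambda$. Hence an invertible affine change over $\F(h)$ turns the components of $Y$ into
\[
\frac{E_r(\Theta)y_1-E_r(0)}{h^2},\qquad\frac{E_r(\Theta)y_2}{h}\ \ (r\neq\lambda),\qquad
\frac{E_\lambda(\Theta)y_2}{P'(\lambda)},\qquad\Theta^ly_i\ \ (i\geq3).
\]
These series have coefficients in $\F[h]$, and at $h=0$ they become the series of lemma \ref{lem:ind}. A relation
among them could be taken with coefficients in $\F[h]$ that are not all divisible by $h$. Setting $h=0$ would then
contradict that lemma.
\end{proof}

\begin{proposition}\label{prop:ker}
For very general parameters, the only quasihomogeneous vector fields of positive degree that commute with $S_Q$
are its constant multiples.
\end{proposition}
\begin{proof}
Let $0\neq V\in\cV_\delta$, $\delta>0$, commute with $S_Q$. Along the solution $t^{-1/d}\cdot Y(s)$, the field $V$
solves the variational equation of \eqref{eq:sys}. By proposition \ref{prop:dense} it does not vanish identically
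there. Its first $k$ components therefore have the form $t^{-a-\delta/d}v(s)$, where $v$ is a nonzero power series
and
\[
P(\Theta+\delta/d)\,v=DQ(y)\,v .
\]
Write $v=s^j(c+O(s))$ with $c\neq0$. Then $P(j\lambda+\delta/d)=\mu_i$ whenever $c_i\neq0$.

For very general parameters, such an equation holds only if it is an identity on $\cA$. This is impossible for
$i\geq3$. Since $|P|$ is strictly increasing on $[0,\infty)$, setting $\lambda=0$ shows that it is impossible for
$i=2$. For $i=1$ it forces $j=0$ and $\delta=d$. So $\delta=d$, and the linear form $V\mapsto v_1(0)$ is injective
on the commuting fields of that degree. These include $S_Q$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of theorem \ref{thm:conv}]
Take the spaces $\cW_\delta$ given by the inner product \eqref{eq:inner}. Statements (1) and (2) follow from
propositions \ref{prop:maj} and \ref{prop:ad}.

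For (3), let $X$ be an analytic perturbation of $S$, and let $\Psi$ be a formal diffeomorphism such that
$\widetilde X=\Psi^*X$ is analytic. Compose $\Psi$ on the right with the inverse of one of its Taylor polynomials of
high order. We may then assume that $\Psi-\id$ has only terms of degree $\geq\delta_0$, so that $\widetilde X$ is a
perturbation of $S$. The transformation $\Psi\circ\Phi_{\widetilde X}$ brings $X$ to normal form, and it agrees with
$\Phi_{\widetilde X}$ in degrees $<\delta_0$. By (A4), $\cU_\delta=\cV_\delta$ for $\delta\geq\delta_0$. So this
transformation is the distinguished normalization of $X$, and $\Psi=\Phi_X\circ\Phi_{\widetilde X}^{-1}$ converges.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:crit}]
We may take $u_0\geq0$. The substitution $\xi(u)=e^{\kappa u/d}\cdot x(e^{\kappa u})$ turns $S$ into the autonomous
system
\[
\xi_i'=\kappa\,\big(p_i\xi_i/d+S_i(\xi)\big),
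\]
and the given solution into a bounded solution $\xi$. Let $\Gamma=\{x(e^{\kappa u}):u_0\leq u\leq u_0+1\}$. By
analyticity, $\Gamma$ satisfies the hypothesis of lemma \ref{lem:tube}. Let $B$ be a ball centred at $0$ whose
interior contains $\Gamma_1$ and the closed $1$-neighbourhood of $\xi([u_0,\infty))$.

By Gronwall's inequality there is an $L>0$ with the following property. Let $T\geq u_0+1$ and
$u_1\in[u_0,u_0+1]$, and take a solution of $S$ that is within $\rho=e^{-LT}$ of the given one at $u=u_1$. Then,
after the substitution, it exists and stays within distance $1$ of $\xi$ for $u_1\leq u\leq T$.

Consequently every orbit that meets $\Gamma_\rho$ meets the interior of $e^{-\kappa T/d}\cdot B$. We have
$|e^{-\kappa T/d}|=\rho^\theta$ with $\theta=\Re\kappa/(dL)$. By lemma \ref{lem:tube}, this set lies in the hull of
$\Gamma_\rho$ when $T$ is large. So $K=\Gamma_\rho$ satisfies definition \ref{def:P}.
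\end{proof}

\begin{proof}[Proof of theorem \ref{thm:gen}]
Let $\Omega$ be the set of all $Q$ for which $S_Q$ lies in the Poincar\'e domain and the kernel of $d_0$ in positive
degrees is $\C S_Q\neq0$. This set is invariant under conjugation by $GL_k(\C)$. It is also open. Indeed, the
Poincar\'e domain is open, $\delta_0$ is locally uniform, and in each of the finitely many degrees below $\delta_0$
the dimension of the kernel is upper semicontinuous.

Take very general parameters in $\cA$ with $\lambda$ not real. Choose $\kappa$ with $\Re\kappa>0$ and
$\Re(\kappa\lambda)>0$. Along $t=e^{\kappa u}$ we have $s\to0$. By proposition \ref{prop:dense}, the solution
$t^{-1/d}\cdot Y(s)$ satisfies the hypotheses of theorem \ref{thm:crit}. With proposition \ref{prop:ker}, this
shows that $Q\in\Omega$ for almost all parameters.

Now fix a map \eqref{eq:Q} for which $P(0),\mu_1,\ldots,\mu_k$ are distinct. For every nearby homogeneous map $Q$,
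the implicit function theorem gives a point $c$ near $e_1$ with $Q(c)=P(0)c$. The matrix $DQ(c)$ is
diagonalizable, and $DQ(c)c=\mu_1c$ by Euler's identity. In an eigenbasis that starts with $c$, the map $Q$ takes
the form \eqref{eq:Q}. So conjugation defines a dominant morphism from $GL_k(\C)\times\cA$ to the space of all $Q$.
Over a nonempty Zariski open set this morphism is a surjective submersion. The preimage of the complement of
$\Omega$ has measure zero, and therefore so does this complement.

It remains to prove uniqueness for $Q\in\Omega$. Let $X_1$ and $X_2$ be perturbations of $S_Q$ in normal form, with
$\Psi^*X_1=X_2$ for a strict $\Psi$. The transformation $\exp(tX_1)\circ\Psi$ also pulls $X_1$ back to $X_2$, and it
equals $\Psi+tS_Q$ up to terms of degree $>d$. Choose $t$ so that its term of degree $d$ lies in $\cU_d$. In all
other positive degrees $\cU_\delta=\cV_\delta$. So this transformation is the distinguished normalization of $X_1$,
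which is the identity. Hence $X_1=X_2$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:sieg}]
Let $S$ lie in the Poincar\'e domain and be close to $x_1^q\,\partial_2$. By theorem \ref{thm:gen}, such $S$ form a
nonempty open set. Put $w=(w_2,\ldots,w_n)=(x_2,\ldots,x_n)/x_1$.

For $|w|\leq8$, the solution that starts at $(1,w)$ meets $\{x_2=0\}$ at a unique time close to $-w_2$. Let $G(w)$
be its first coordinate at that time. Then $G$ is holomorphic, $G(0)=1$ and $|G|\leq1.1$. By homogeneity,
$g=x_1G(w)$ is a first integral of $S$.

Expand $G^\delta=\sum G_l$ into homogeneous polynomials, so that $|G_l(w)|\leq1.1^\delta(|w|/8)^l$. The polynomial
$f=x_1^\delta\sum_{l\leq\delta}G_l(w)$ belongs to $\cP_\delta$, and $f(1,0,\ldots,0)=1$. Moreover
\begin{align*}
|f-g^\delta|&\leq(1.1/4)^\delta|x|^\delta&&\text{if }|w|\leq2,\\
|f|&\leq(\delta+1)(1.1/\sqrt2)^\delta|x|^\delta&&\text{if }|w|\geq1\text{ or }x_1=0 .
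\end{align*}
For large $\delta$, each ball of radius $1/\delta$ centred on the unit sphere lies in one of these two regions.
Since $S(g^\delta)=0$, Cauchy's estimates give $|S(f)|\leq C\delta^2\,0.78^\delta$ on the unit sphere.

On $\cP_\delta$, the norm in the statement lies between the supremum on the unit sphere and
$C(\delta+1)^{(n-1)/2}$ times that supremum. For $V=fS$ we have $d_0V=S(f)\,S$, and hence
$\|d_0V\|\leq0.79^\delta\|V\|$ for large $\delta$. By proposition \ref{prop:ad}, $d_0$ is injective in large
degrees. Its smallest nonzero singular value on $\cV_{\delta+d}$ is therefore at most $0.79^\delta$, which proves
the theorem.
\end{proof}

\end{document}
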